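\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ee}{\varepsilon}
\newcommand{\qi}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}

\title[Invariant subspaces and Brown measure]{On the invariant subspaces of $a_0+c$, with $c$ circular: a classification by Brown measure}
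\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a=a_0+c$, where $c$ is circular and $*$-free from an element $a_0$ that has matrix approximations. Examples are Voiculescu's circular operator, and $x+\qi y$ with $x,y$ free, $x$ semicircular and $y$ free Poisson of parameter larger than $1$.

We determine all the hyperinvariant subspaces of $a$, and all the invariant subspaces affiliated with $W^*(a_0,c)$. The two lattices coincide, and they are isomorphic to the lattice of all measures $\nu$ with $0\le\nu\le\mu_a$, where $\mu_a$ is the Brown measure. The subspaces of Haagerup and Schultz correspond to the restrictions of $\mu_a$ to Borel sets. They are dense in the lattice but do not exhaust it.

For deformed Ginibre matrices we show that the span of a set of eigenvectors depends, asymptotically, only on the distribution of the corresponding eigenvalues.
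\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Brown measure \cite{Br} of an element in a tracial von Neumann algebra is the analogue of the eigenvalue distribution of a matrix. It has been computed for $R$-diagonal elements \cite{HL}, for $x+\qi y$ with $y$ semicircular \cite{HH}, and for circular and elliptic perturbations of an arbitrary element \cite{BYZ}. Lehner, Nica, Szpojankowski and Zhong \cite{LNSZ}, whose paper is our starting point, treated $x+\qi y$ with $y$ free Poisson. The Brown measure is now also known to govern the eigenvalues of all polynomials in Ginibre or GUE matrices \cite{Han,CKMYZ}.

We ask what a Brown measure, once computed, says about the operator. The spectral distribution of a normal operator classifies its hyperinvariant subspaces: they are the spectral subspaces. The existence half of this statement survives without normality. After work of Dykema and Haagerup on the circular operator \cite{DH1,DH2} and of \'Sniady and Speicher on $R$-diagonal operators \cite{SS}, Haagerup and Schultz \cite{HS2} attached a hyperinvariant subspace to every Borel set. It is natural to ask whether there are other subspaces, and what they are. To our knowledge this had not been answered even for the circular operator.

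We give a complete answer in the following framework, which is kept throughout.
\begin{itemize}
\item $(\cA,\varphi)$ is a $W^*$-probability space with a faithful trace, generated by $*$-free elements $a_0$ and $c$, where $c\ne0$ is circular.
\item There is a norm-bounded sequence $A_N^0\in M_N(\bC)$ converging to $a_0$ in $*$-distribution. Equivalently, $W^*(a_0)$ is Connes embeddable.
\item $a=a_0+c$. Its Brown measure $\mu_a$ is absolutely continuous \cite[Theorem 7.10]{BYZ}.
\end{itemize}

\subsection{Invariant projections, and the main theorem}

Let $\Lat(a)$ be the lattice of projections $p\in\cA$ with $ap=pap$. To such a $p$ we attach the measure
\[
\nu_p:=\varphi(p)\,\mu_{pap},
\]
where the Brown measure is computed in $p\cA p$. One has $0\le\nu_p\le\mu_a$. The Haagerup--Schultz projection $P(a,B)$ of a Borel set $B$ has measure $\mu_a|_B$. A closed subspace is \emph{hyperinvariant} if it is invariant under every bounded operator commuting with $a$; here $\cA$ acts in any faithful normal representation. We write $\|b\|_2=\varphi(b^*b)^{1/2}$.

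\begin{theorem}\label{thm:main}
In the framework above, the following hold.
\begin{enumerate}[$1^o$]
\item The map $p\mapsto\nu_p$ is a bijection from $\Lat(a)$ onto the set of measures $\nu$ with $0\le\nu\le\mu_a$. One has $p\le p'$ if and only if $\nu_p\le\nu_{p'}$.
\item This map is a homeomorphism, from the norm $\|\cdot\|_2$ to the weak topology. In particular $\Lat(a)$ is compact.
\item The Haagerup--Schultz projections are dense in $\Lat(a)$. They are exactly the elements which have a complement in this lattice.
\item $\Lat(a)$ is contained in $W^*(a)$, and it is the lattice of all hyperinvariant subspaces of $a$.
\end{enumerate}
\end{theorem}

Thus the subspaces are indexed by measurable functions $d\nu/d\mu_a$ with values in $[0,1]$. The Haagerup--Schultz subspaces are those for which the values lie in $\{0,1\}$.

\subsection{Consequences for $x+\qi y$ and for random matrices}

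Say that a compactly supported law on $\mathbb R$ \emph{has a semicircular component} if it is the free convolution of some law with a non-degenerate semicircle law.

\begin{corollary}\label{cor:xy}
Let $x,y$ be free selfadjoint elements whose laws have semicircular components. Then the conclusions of Theorem~\ref{thm:main} hold for $x+\qi y$ in $W^*(x,y)$. Every free Poisson law of parameter $\lambda>1$ has a semicircular component.
\end{corollary}

Let $A_N=A_N^0+G_N$, where $G_N$ has independent centered complex Gaussian entries of variance $\varphi(c^*c)/N$. For a set $I$ of eigenvalues of $A_N$, let $P_I$ be the orthogonal projection onto the span of the corresponding eigenvectors, and put $\nu_I=\frac1N\sum_{z\in I}\delta_z$. Let $d$ be the bounded Lipschitz distance on finite measures.

\begin{theorem}\label{thm:matrix}
For every $\ee>0$ there is $\delta>0$ such that, with probability tending to $1$, all pairs of sets $I,I'\subset\spec(A_N)$ satisfy
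\[
d(\nu_I,\nu_{I'})\le\delta\quad\Longrightarrow\quad \tfrac1N\Tr(P_I-P_{I'})^2\le\ee^2 .
\]
\end{theorem}

\begin{remark}
The setting of \cite{LNSZ} allows more general $x$ and every $\lambda>0$. Our proof needs Gaussian noise in both the real and the imaginary part. It does not cover, for instance, a Bernoulli $x$ or the case $\lambda\le1$, and we leave these open.
\end{remark}

\subsection{A worked example: the circular operator}

Take $a_0=0$ and $\varphi(c^*c)=1$, so that $\mu_c$ is uniform on the unit disc.

$1^o$ The measures $t\mu_c$ give a canonical continuous chain $(p_t)_{0\le t\le1}$ of hyperinvariant projections. For $s<t$, the compression of $c$ to $p_t-p_s$ has the same Brown measure as $c$. No $p_t$ with $0<t<1$ is a Haagerup--Schultz projection.

$2^o$ Let $B_n$ be the union of the black squares of a checkerboard of mesh $1/n$. The subspaces $P(c,B_n)$ and $P(c,\bC\setminus B_n)$ have trivial intersection, and for a normal operator they would be orthogonal. Here both converge to $p_{1/2}$.

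$3^o$ Split the eigenvectors of a Ginibre matrix into two groups by tossing a fair coin for each. The groups span complementary subspaces of $\bC^N$. By Theorem~\ref{thm:matrix}, all but $o(N)$ of the principal angles between these subspaces are $o(1)$, in probability.

\subsection{Comments on the proof and on earlier work}

The central statement is $\nu_{p\wedge p'}=\nu_p\wedge\nu_{p'}$. Consider two spectral subspaces of $A_N$, with principal angles $\theta_j$. Each pair of eigenvalues $z,w$, one from each subspace, contributes about $1/(N|z-w|^2)$ to $-\sum\log\sin^2\theta_j$. If the two eigenvalue distributions overlap, the total is large, because $|z|^{-2}$ is not integrable at the origin of the plane. Two further arguments are needed. First, the large total must come from a positive proportion of the angles. Second, an invariant projection in $\cA$ yields only almost invariant subspaces of $A_N$, and these must be made invariant.

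The closest precedent is the chain of hyperinvariant subspaces which Dykema and Haagerup \cite{DH3} found for the quasinilpotent DT-operator, whose Brown measure is a point mass. Their triangular models for $c$ \cite{DH2} also contain many invariant projections, but in an algebra which a priori is larger than $W^*(c)$. Dykema and Krishnaswamy-Usha \cite{DK} showed that the smallest angle between $P(c,B)$ and $P(c,\bC\setminus B)$ is not bounded below. Angles between two eigenvectors were studied in \cite{BGZ}.

The sum over pairs of eigenvalues is a version, for subspaces, of the product formula of Chalker and Mehlig \cite{CM}. The volume comparison in Section~\ref{sec:lift} adapts ideas of \'Sniady \cite{Sn1,Sn2}. Smaller borrowings are indicated where they occur.

\subsection{Organization of the paper}

Section 2 contains background. Section 3 estimates angles between spectral subspaces of matrices. Section 4 lifts invariant projections to matrices. Section 5 proves the formula for $\nu_{p\wedge p'}$, and Section 6 deduces the results stated above.

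\section{Background}

\subsection{Brown measure and invariant projections}

Put $L_\nu(w)=\int\log|w-z|\,d\nu(z)$. The Brown measure of $b$ is determined by $L_{\mu_b}(w)=\varphi(\log|w-b|)$. We define $\nu_p$ as above for invariant projections of any element in any $W^*$-probability space. For matrices it is the eigenvalue counting measure of the restriction, divided by $N$. We use three known results.

\smallskip
(B1) \cite{Br}, \cite[Proposition 2.24]{HS1}. If $p$ is invariant for $b$, then $\mu_b=\nu_p+\varphi(1-p)\mu_{(1-p)b(1-p)}$. Hence, for invariant $q\le p$,
\[
\nu_p-\nu_q=\varphi(p-q)\,\mu_{(p-q)b(p-q)}\ge0 .
\]

(B2) \cite[Theorem 1.1]{HS2}. For each Borel set $B$ there is a unique invariant projection $P(b,B)$ whose measure is $\mu_b|_B$. It is hyperinvariant, belongs to $W^*(b)$, and does not depend on the ambient algebra.

\smallskip
(B3) \cite{Sch}. Commuting elements $b_1,b_2$ have a joint Brown measure, which gives $B_1\times B_2$ the mass $\varphi(P(b_1,B_1)\wedge P(b_2,B_2))$. Its image under $(z,w)\mapsto z-w$ is $\mu_{b_1-b_2}$. In particular, for arbitrary $b_1,b_2$,
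\[
(\varphi\otimes\varphi)\big(\log|b_1\otimes1-1\otimes b_2|\big)=\iint\log|z-w|\,d\mu_{b_1}(z)\,d\mu_{b_2}(w).
\]

\begin{lemma}\label{lem:cont}
Let $p_n$ be invariant for $b_n$, with $\sup\|b_n\|<\infty$. Suppose that $(b_n,p_n)\to(b,p)$ in $*$-distribution and $\mu_{b_n}\to\mu_b$ weakly. Then $p$ is invariant for $b$, and $\nu_{p_n}\to\nu_p$ weakly.
\end{lemma}

\begin{proof}
Invariance is the condition $\|(1-p)bp\|_2=0$, which passes to the limit. We have
\[
L_{\nu_p}(w)=\inf_{\eta>0}\tfrac12\varphi\big(p\log(|p(w-b)p|^2+\eta)\big),
\]
so $\limsup L_{\nu_{p_n}}\le L_{\nu_p}$. By (B1), the same argument gives $\limsup L_{\mu_{b_n}-\nu_{p_n}}\le L_{\mu_b-\nu_p}$. Let $\nu$ be a weak limit point of $(\nu_{p_n})$. Weak convergence of measures with bounded supports implies convergence of potentials in $L^1_{\rm loc}$. Therefore $L_\nu\le L_{\nu_p}$ and $L_{\mu_b-\nu}\le L_{\mu_b-\nu_p}$ almost everywhere. The sums of the two sides agree, so both are equalities, and $\nu=\nu_p$.
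\end{proof}

\subsection{The matrix model}

By scaling we assume $\varphi(c^*c)=1$. We put $\tr=\frac1N\Tr$, also for submatrices, and $\|M\|_2^2=\tr M^*M=\frac1N\|M\|_{\HS}^2$. The density of $A_N$ is
\[
\gamma(A)=\text{const}\cdot\exp\big(-N^2\|A-A_N^0\|_2^2\big),
\]
and the spectrum of $A_N$ is almost surely simple. Fix $R\ge\sup\|A_N^0\|+3$. Recall that $\bP(\|G_N\|>3)$ is exponentially small, that $(A_N^0,G_N)\to(a_0,c)$ in $*$-distribution \cite{Vo}, and that $\mu_{A_N}\to\mu_a$ \cite{Sn1}. Both limits hold in probability.

Split $\bC^N$ into consecutive coordinate blocks, with projections $E_0,E_1,\dots$, and let $F_0$ be the resulting flag. Let $\fb$ be the space of block upper triangular matrices, and $\fn$ that of strictly block lower triangular ones. Write $M_-$ for the component of $M$ in $\fn$. For $T\in\fb$ define
\[
\Lambda_T:\fn\to\fn,\quad \Lambda_TK=[T,K]_-,\qquad J(T)=|\det\Lambda_T|^2 .
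\]
The $(i,j)$ block of $\Lambda_TK$ is $T_{ii}K_{ij}-K_{ij}T_{jj}$, plus terms involving blocks of $K$ further from the diagonal. So $\Lambda_T$ is triangular, and
\begin{equation}\label{eq:J}
J(T)=\prod_{i>j}\ \prod_{z\in\spec T_{ii}}\ \prod_{w\in\spec T_{jj}}|z-w|^2 .
\end{equation}

The map $K\mapsto(1+K)F_0$ is an injective chart from $\fn$ into the flag manifold. Let $dU$ be the Haar measure on $U(N)$, normalized so that its image on the flag manifold has density $1$ in this chart at $K=0$. The following is the block form of the usual Jacobian formula for Schur decomposition.

\begin{lemma}\label{lem:schur}
Let $\mathscr X\subset\fb$ be measurable and stable under conjugation by block diagonal unitaries. The expected number of flags $UF_0$ such that $U^*A_NU\in\mathscr X$ is
\[
\int dU\int_{\mathscr X}J(T)\,\gamma(UTU^*)\,dT .
\]
\end{lemma}

\begin{proof}
The map $(K,T)\mapsto e^{K-K^*}Te^{K^*-K}$ has differential $(K,\dot T)\mapsto\dot T-[T,K-K^*]$ at $(0,T)$. Since $[T,K^*]\in\fb$, its real Jacobian is $J(T)$. Apply unitary invariance and the area formula.
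\end{proof}

The next lemma uses the negative second moment identity of Tao and Vu \cite{TV}.

\begin{lemma}\label{lem:wegner}
$1^o$ Let $n\le N$ and $M\in M_n(\bC)$. Let $G$ be an $n\times n$ matrix of independent centered complex Gaussians of variance $1/N$. Then $\bE\tr|M+G|^{-2/3}\le8$.

$2^o$ Let $q\le q'$ be invariant projections for $a$, in any $W^*$-probability space containing it, and let $e=q'-q$. For $w\in\bC$ and $s>0$, the spectral projection of $|e(w-a)e|$ for $[0,s]$, computed in the corner $e$, has trace at most $8s^{2/3}$.
\end{lemma}

\begin{proof}
$1^o$ Let $\sigma_1\le\dots\le\sigma_n$ be the singular values of $M+G$. Delete $k\le n/2$ columns to obtain a matrix $Y$. Then $\Tr(Y^*Y)^{-1}=\sum d_j^{-2}$, where $d_j$ is the distance from the $j$th column of $Y$ to the span of the others. Given the other columns, $d_j$ is the norm of a shifted Gaussian vector in $\bC^{k+1}$.

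For $k\ge1$ this gives $\bE d_j^{-2}\le N/k$. By interlacing $k\sigma_{2k}^{-2}\le\Tr(Y^*Y)^{-1}$, so $\bE\sigma_{2k}^{-2/3}\le(N/k)^{2/3}$. Summing, $\sum_{j\ge2}\bE\sigma_j^{-2/3}\le6N$. For $k=0$ we get $\bE\sigma_1^{-1}\le\sum\bE d_j^{-1}\le\sqrt\pi N^{3/2}$, so $\bE\sigma_1^{-2/3}\le2N$.

$2^o$ By $1^o$ and Fatou's lemma, $\varphi(|w-a|^{-2/3})\le8$. This proves the claim for $e=1$. By the min--max principle, restriction to an invariant projection does not increase the trace of the spectral projection in question. Taking adjoints does not change it. Restrict to $q'$, take the adjoint, and restrict to $e$.
\end{proof}

\subsection{Admissible tuples}

We will need invariant projections which may lie outside $\cA$ but are visible in the matrix model.

\begin{definition}
Let $p_1,\dots,p_m$ be projections in a $W^*$-probability space containing a copy of $a$. The tuple $(a,p_1,\dots,p_m)$ is \emph{admissible} if the following holds for every open neighborhood $\mathcal O$ of its $*$-distribution. The probability $\pi_N$ that $\|A_N\|\le R$ and that there are projections $P_1,\dots,P_m$ with $(A_N,P_1,\dots,P_m)$ distributed in $\mathcal O$ satisfies $\limsup N^{-2}\log\pi_N=0$.
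\end{definition}

Subtuples of admissible tuples are admissible, and so are their limits in $*$-distribution. One may also append any projection from $W^*(a,p_1,\dots,p_m)$. Indeed, approximate it in $\|\cdot\|_2$ by a selfadjoint $*$-polynomial, evaluate the polynomial on the matrices, and take the spectral projection for $(\frac12,\infty)$. The same argument, with polynomials in $A_N^0$ and $G_N$, shows that projections in $\cA$ always form an admissible tuple with $a$.

\section{Angles between spectral subspaces of matrices}

\subsection{A lower bound for the determinant of the angles}

Let $A$ have simple spectrum. For $I\subset\spec A$, let $V(I)$ be the span of the corresponding unit eigenvectors, and let $g(I)$ be the logarithm of their Gram determinant. For disjoint sets $I_0,I_1,I_2$ put
\[
\ell(I_1,I_2\mid I_0)=g(I_0\cup I_1)+g(I_0\cup I_2)-g(I_0\cup I_1\cup I_2)-g(I_0).
\]
This is symmetric in $I_1,I_2$, and it satisfies the chain rule
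\begin{equation}\label{eq:chain}
\ell(I_1\cup I_1',I_2\mid I_0)=\ell(I_1,I_2\mid I_0)+\ell(I_1',I_2\mid I_0\cup I_1).
\end{equation}

To interpret it, let $W_i=V(I_0\cup I_i)\ominus V(I_0)$ for $i=1,2$, and $W=W_1+W_2$. Write $A$ as a block triangular matrix $T$ in the decomposition $V(I_0)\oplus W_1\oplus(W\ominus W_1)\oplus\text{(rest)}$, with blocks numbered $0,1,2,3$. Then $W_2=\{(X\xi,\xi):\xi\in W\ominus W_1\}$, where $X$ is determined by
\begin{equation}\label{eq:sylv}
T_{12}=XT_{22}-T_{11}X .
\end{equation}
Computing the Gram determinants modulo $V(I_0)$ gives
\begin{equation}\label{eq:ell}
\ell(I_1,I_2\mid I_0)=\log\det(1+X^*X)\ge0 .
\end{equation}

\begin{proposition}\label{prop:hua}
Let $\rho>0$ and $1\le n\le N\rho^2$. Outside an event of probability at most $4^Ne^{-n^2}$, the matrix $A_N$ satisfies
\[
\ell(I_1,I_2\mid I_0)\ge\frac{n^2}{10N\rho^2}
\]
for all disjoint $I_0,I_1,I_2$ such that $|I_1|=|I_2|=n$ and $|z-w|\le\rho$ for all $z\in I_1$, $w\in I_2$.
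\end{proposition}

\begin{proof}
We first bound an integral of Hua \cite{Hua}. If $X=(X',v)$ has last column $v$, then
\[
\det(1+XX^*)=\det(1+X'X'^*)\big(1+v^*(1+X'X'^*)^{-1}v\big).
\]
Also $\int_{\bC^n}(1+|v|^2)^{-\beta}dv=\pi^n\Gamma(\beta-n)/\Gamma(\beta)\le(\pi/(\beta-n))^n$. Integrating one column at a time lowers the exponent by $1$ at each step. So for $\beta>2n$,
\begin{equation}\label{eq:hua}
\int_{M_n(\bC)}\det(1+X^*X)^{-\beta}\,dX\le\Big(\frac{\pi}{\beta-2n}\Big)^{n^2}.
\end{equation}

Now fix $|I_0|$ and apply Lemma~\ref{lem:schur} with four blocks. Fix $U$ and all blocks of $T$ except $T_{12}$. By \eqref{eq:J}, $J(T)$ does not depend on $T_{12}$. So the normalized integrand makes $T_{12}$ a shifted Gaussian matrix, with density at most $(N/\pi)^{n^2}$. The map $X\mapsto T_{12}$ in \eqref{eq:sylv} has real Jacobian $\prod|z-w|^2\le\rho^{2n^2}$. Hence $X$ has density at most $(N\rho^2/\pi)^{n^2}$.

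Take $\beta=e^2N\rho^2+2n\le10N\rho^2$. By \eqref{eq:hua}, $\bE\det(1+X^*X)^{-\beta}\le e^{-2n^2}$. By Markov's inequality, the asserted bound fails with conditional probability at most $e^{-n^2}$. The expected number of bad triples is therefore at most $e^{-n^2}$ times the number of all triples, which is at most $4^N$.
\end{proof}

\subsection{Contour integrals in a Schatten class}

Recall that $M\mapsto\Tr|M|^{1/4}$ is subadditive. It is not convex, so it cannot be estimated under an integral sign. For holomorphic integrands there is a substitute, based on Riesz factorization as in \cite{HP}.

\begin{lemma}\label{lem:riesz}
Let $f$ be holomorphic near the disc $|w-w_0|\le s$, with values in the invertible matrices. Let $m$ be the mean of $\Tr|f|^{1/4}$ on the boundary circle. If $\Gamma$ is an arc of length at most $1$ in $|w-w_0|\le s/2$, then
\[
\Tr\Big|\int_\Gamma f(w)\,dw\Big|^{1/4}\le Cm ,
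\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
By the Wiener--Masani theorem \cite{WM}, a positive matrix function on the circle which is bounded and has bounded inverse equals $g^*g$, with $g,g^{-1}\in H^\infty$. Apply this to $|f|$ and put $h=fg^{-1}$. Then $h,h^{-1}\in H^\infty$, and $h^*h=gg^*$ on the circle. There, the singular values of both $g$ and $h$ are the square roots of those of $f$.

Factoring $h$ and $g$ in the same way, we get $f=g_1g_2g_3g_4$, with $\Tr|g_i|=\Tr|f|^{1/4}$ on the circle. Expand in powers of $(w-w_0)/s$. Every Taylor coefficient of $g_i$ has trace norm at most $m$. The $j$th coefficient $f_j$ of $f$ is a sum of at most $(j+1)^3$ products of four such coefficients. H\"older's inequality gives $\Tr|f_j|^{1/4}\le(j+1)^3m$. Integrating term by term, we obtain the claim with $C=\sum_j(j+1)^32^{-j/4}$.
\end{proof}

\section{Lifting invariant projections to matrices}\label{sec:lift}

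\begin{proposition}\label{prop:lift}
Let $(a,q,q')$ be admissible, where $q\le q'$ are distinct invariant projections. Along a subsequence of the integers $N$, there are measurable sets $\mathscr G_N\subset M_N(\bC)$ with
\[
\bP(A_N\in\mathscr G_N)\ge e^{-o(N^2)}
\]
and with the following property. Each $A\in\mathscr G_N$ has norm at most $3R+1$ and has invariant projections $Q\le Q'$ such that, uniformly over $\mathscr G_N$:
\begin{enumerate}[$1^o$]
\item $(A,Q,Q')\to(a,q,q')$ in $*$-distribution;
\item $\nu_{Q'}-\nu_Q\to\nu_{q'}-\nu_q$ weakly;
\item the compression $\widetilde A$ of $A$ to the range of $Q'-Q$ satisfies
\[
\int_{|w|\le R+1}\tr|w-\widetilde A|^{-1/4}\,d^2w\le C_R ,
\]
where $C_R$ depends only on $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $e_0=q$, $e_1=q'-q$, $e_2=1-q'$, and $a_i=e_iae_i$, $\nu_i=\varphi(e_i)\mu_{a_i}$. By Lemma~\ref{lem:wegner} the potentials $L_{\nu_i}$ are locally bounded. So
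\[
\mathcal I=2\sum_{i>j}\iint\log|z-w|\,d\nu_i(z)\,d\nu_j(w)
\]
is finite. Choose three blocks with $\tr E_i\to\varphi(e_i)$, taking $E_i=0$ if $e_i=0$. Below, $C$ denotes constants depending only on $R$. We will bound a probability from above by the integral of Lemma~\ref{lem:schur} with a regularized Jacobian, and then remove the regularization by adding noise.

\smallskip
\textbf{Step 1. Flags near an almost invariant flag.}
Projections which nearly have the distribution of $(q,q')$ are close in $\|\cdot\|_2$ to a nested pair with our chosen ranks. Hence admissibility and a diagonal argument give, along a subsequence, sets $\mathscr S_N$ with $\bP(A_N\in\mathscr S_N)\ge e^{-o(N^2)}$ and the following property. Each $A\in\mathscr S_N$ has norm at most $R$ and has a unitary conjugate $\widehat A=U_A^*AU_A$ such that, uniformly,
\[
(\widehat A,E_0,E_1,E_2)\to(a,e_0,e_1,e_2).
\]
Choose positive numbers $\delta=\delta_N\to0$ with $\|\widehat A_-\|_2\le\delta^2$ on $\mathscr S_N$.

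For $K\in\fn$ with $\|K\|\le6\delta$, write $1+K=u_Kb_K$ with $u_K$ unitary, $b_K\in\fb$ and $\|b_K-1\|\le C\delta$. Here $b_K$ is the block Cholesky factor of $(1+K)^*(1+K)$; the bound does not depend on $N$ because there are only three blocks. Decompose
\[
u_K^*\widehat Au_K=b_K(1+K)^{-1}\widehat A(1+K)b_K^{-1}=T_K+Y_K,\qquad T_K\in\fb,\ Y_K\in\fn .
\]
We have $(1+K)^{-1}\widehat A(1+K)=\widehat A+[\widehat A,K]+O(\delta^2)$, and conjugation by $b_K$ preserves $\fb$. It follows that
\begin{equation}\label{eq:near}
\|T_K-\widehat A\|_2\le C\delta,\qquad\|Y_K\|_2\le C\delta,\qquad\|Y_K-\Lambda_{T_K}K\|_2\le C\delta^2 .
\end{equation}
Moreover $\|T_K\|\le3R$, and the diagonal blocks of $T_K$ have norm at most $R$. Let $\mathscr T_N$ be the closure of the set of all these $T_K$ and their conjugates by block diagonal unitaries. Then $(T,E_0,E_1,E_2)\to(a,e_0,e_1,e_2)$ uniformly for $T\in\mathscr T_N$.

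Left translations of the group $1+\fn$ preserve Lebesgue measure. So the invariant measure on flags has density $|\det(K'\mapsto(b_KK'b_K^{-1})_-)|^2$ at the point $K$ of the chart. This density is at least $(1-C\delta)^{N^2}=e^{-o(N^2)}$.

\smallskip
\textbf{Step 2. An upper bound for $\bP(A_N\in\mathscr S_N)$.}
Let $D=\dim_\bC\fn$ and $H_T=\Lambda_T\Lambda_T^*+\delta$. For $Y\in\fn$ put
\[
\phi_T(Y)=\Big(\frac N{\pi\delta^2}\Big)^{D}\exp\Big(-\frac N{\delta^2}\|H_T^{-1/2}Y\|_{\HS}^2\Big),
\]
so that $\int\phi_T(Y)\,dY=\det H_T$. Since $\|H_T^{-1/2}\Lambda_T\|\le1$ and $\|H_T^{-1/2}\|\le\delta^{-1/2}$, \eqref{eq:near} gives
\[
\|H_{T_K}^{-1/2}Y_K\|_{\HS}\le\|K\|_{\HS}+C\delta^{3/2}\sqrt N .
\]
As $\|K\|_{\HS}\le6\delta\sqrt N$, we deduce
\[
\phi_{T_K}(Y_K)\ge e^{-o(N^2)}\Big(\frac N{\pi\delta^2}\Big)^{D}e^{-N\|K\|_{\HS}^2/\delta^2}.
\]
Apart from the first factor, the right side is the density of $\delta(G_N)_-$. This matrix has norm at most $2\delta\|G_N\|\le6\delta$ with probability tending to $1$. Integrate over the flags $U_A(1+K)F_0$, and write $U^*AU=T+Y$ with $T\in\fb$, $Y\in\fn$. We find that for every $A\in\mathscr S_N$,
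\[
\int\mathbf 1\{T\in\mathscr T_N,\ \|Y\|_2\le C\delta\}\,\phi_T(Y)\,dU\ge e^{-o(N^2)} .
\]
Multiply by $\gamma(A)$ and integrate in $A$. For fixed $U$ the change of variables $A\mapsto(T,Y)$ is an isometry. On the domain of integration $\gamma(A)\le e^{C\delta N^2}\gamma(UTU^*)$. Integrating out $Y$, we obtain
\begin{equation}\label{eq:upper}
e^{-o(N^2)}\le\int dU\int_{\mathscr T_N}\det H_T\ \gamma(UTU^*)\,dT .
\end{equation}

We now bound $\det H_T$. The $*$-moments of $\Lambda_T$, normalized by $N^2$, converge to those of
\[
\Lambda=e\,(a\otimes1-1\otimes a^{\rm op})\,e,\qquad e=\sum_{i>j}e_i\otimes e_j^{\rm op}.
\]
This element is triangular, with diagonal blocks $a_i\otimes1-1\otimes a_j^{\rm op}$. By (B1) and (B3),
\[
\inf_{\eta>0}\,(\varphi\otimes\varphi)\big(e\log(\Lambda\Lambda^*+\eta)\big)=\mathcal I .
\]
Since $\delta\to0$, we have $\det H_T\le e^{N^2\mathcal I+o(N^2)}$ uniformly on $\mathscr T_N$. Thus \eqref{eq:upper} becomes
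\begin{equation}\label{eq:mass}
e^{N^2\mathcal I}\int dU\int_{\mathscr T_N}\gamma(UTU^*)\,dT\ge e^{-o(N^2)} .
\end{equation}

\smallskip
\textbf{Step 3. Noise in the diagonal blocks.}
The singular value distribution of $w-T_{ii}$ converges to that of $w-a_i$, uniformly for $T\in\mathscr T_N$ and $|w|\le R+1$. By Lemma~\ref{lem:wegner}.$2^o$, we can choose $\ee=\ee_N\to0$, with $\ee\ge1/N$, such that $w-T_{ii}$ has at most $CN(s+\ee)^{2/3}$ singular values in $[0,s]$ for every $s>0$.

Put $Z=\ee\sum_iE_iG_NE_i$. The expected number of singular values of $w-T_{ii}-Z_{ii}$ in $[0,s]$ is at most $CN(s+\ee)^{2/3}$, by the norm bound on $G_N$. It is also at most $8N(s/\ee)^{2/3}$, by Lemma~\ref{lem:wegner}.$1^o$. Use the first bound for $\ee^2\le s\le1$ and the second for $s\le\ee^2$. In both cases we get $CNs^{1/3}$. Hence
\begin{equation}\label{eq:neg}
\bE\tr|w-T_{ii}-Z_{ii}|^{-1/4}\le C\qquad(T\in\mathscr T_N,\ |w|\le R+1).
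\end{equation}

The logarithm is therefore uniformly integrable for these singular value distributions. For any $T\in\mathscr T_N$ and $w_N\to w$ in the disc, it follows that
\[
\tfrac1N\log|\det(w_N-T_{ii}-Z_{ii})|\longrightarrow L_{\nu_i}(w)\quad\text{in }L^1(\bP).
\]
Since the sequences are arbitrary, $L_{\nu_i}$ is continuous on the disc, and the convergence is uniform in $w$ and $T$.

This has two consequences. First, integrating in $w$ against the Laplacian of a test function shows that the eigenvalue measure of $T_{ii}+Z_{ii}$ converges to $\nu_i$ in probability. Second, the blocks of $Z$ are independent, so we may condition on block $j$ and let $w$ run through its eigenvalues. By \eqref{eq:J}, $N^{-2}\log J(T+Z)\to\mathcal I$ in probability, uniformly in $T$.

Together with \eqref{eq:neg} and Markov's inequality, this gives the following. For each $T\in\mathscr T_N$, with probability at least $\frac12$, we have $\|Z\|\le3\ee$, the bound $J(T+Z)\ge e^{N^2\mathcal I-o(N^2)}$, and properties $1^o$--$3^o$ for the triple $(T+Z,E_0,E_0+E_1)$. The rates of convergence do not depend on $T$. Let $\mathscr X_N$ be the set of matrices in $\fb$ of norm at most $3R+1$ which have $1^o$--$3^o$ with these rates.

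\smallskip
\textbf{Step 4. Conclusion.}
If $\|Z\|\le3\ee$, then $\gamma(U(T+Z)U^*)\ge e^{-C\ee N^2}\gamma(UTU^*)$. Translate the variable $T$ by $Z$ and average over $Z$. By Step 3 and \eqref{eq:mass},
\begin{align*}
\int dU\int_{\mathscr X_N}J(T)\,\gamma(UTU^*)\,dT
&\ge\tfrac12e^{N^2\mathcal I-o(N^2)}\int dU\int_{\mathscr T_N}\gamma(UTU^*)\,dT\\
&\ge e^{-o(N^2)} .
\end{align*}
Let $\mathscr G_N$ be the set of unitary conjugates of matrices in $\mathscr X_N$. A matrix with simple spectrum has at most $3^N$ invariant flags with three blocks. By Lemma~\ref{lem:schur}, the left side is at most $3^N\bP(A_N\in\mathscr G_N)$.
\end{proof}

\section{The intersection of two invariant subspaces}

\begin{theorem}\label{thm:meet}
If $p,p'$ are invariant projections and $(a,p,p')$ is admissible, then
\[
\nu_{p\wedge p'}=\nu_p\wedge\nu_{p'} .
\]
In particular, $\nu_p\le\nu_{p'}$ implies $p\le p'$.
\end{theorem}

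\begin{proof}
The second statement follows from the first by comparing total masses. Put $q=p\wedge p'$, $\alpha=\nu_p-\nu_q$ and $\beta=\nu_{p'}-\nu_q$. These are positive absolutely continuous measures, and we must show that they are mutually singular.

Suppose they are not. Then both densities are at least some $\kappa\in(0,1]$ on a set $\Omega$ of positive area. By the Lebesgue density theorem there is a square $S\subset\{|w|\le R+\frac34\}$, of side $s_0\le\frac12$, with $|S\setminus\Omega|\le10^{-3}|S|$. Put $c_1=10^{-7}\kappa^2s_0^2$. Let $k=2^m$ be a large integer, fixed until the end of the proof. Constants $C$ will not depend on $k$ or $N$.

\smallskip
\textbf{Step 1. Interlaced spectra.}
Cut $S$ into $k^2$ squares of side $r=s_0/k$. In each such square $\sigma$, take the two open discs $D_\sigma,D_\sigma'$ of radius $r/16$ whose centers lie at distance $r/4$ to the left and to the right of the center of $\sigma$. Any two of these centers are at least $r/2$ apart. Put $B=\bigcup D_\sigma$ and $B'=\bigcup D'_\sigma$.

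Call $\sigma$ \emph{good} if $|\sigma\setminus\Omega|\le r^2/200$. At least half of the squares are good, and for good $\sigma$,
\begin{equation}\label{eq:good}
\alpha(D_\sigma)>\kappa r^2/200,\qquad\beta(D'_\sigma)>\kappa r^2/200 .
\end{equation}

Using Haagerup--Schultz projections in the corners, define
\[
p_1=q+P\big((p-q)a(p-q),B\big),\qquad p_2=q+P\big((p'-q)a(p'-q),B'\big),
\]
and $q'=p_1\vee p_2$. These are invariant for $a$, with $p_1\le p$, $p_2\le p'$ and $p_1\wedge p_2=q$. By (B1), $\nu_{q'}-\nu_q$ dominates both $\alpha|_B$ and $\beta|_{B'}$, which have disjoint supports. Also $\varphi(q'-q)=\varphi(p_1-q)+\varphi(p_2-q)$ by Kaplansky's formula. Hence
\[
\nu_{q'}-\nu_q=\alpha|_B+\beta|_{B'} .
\]
Let $\tilde a=(q'-q)a(q'-q)$. By the uniqueness in (B2),
\begin{equation}\label{eq:HS}
p_1-q=P(\tilde a,B),\qquad p_2-q=P(\tilde a,B').
\end{equation}

\smallskip
\textbf{Step 2. Choice of matrices.}
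The triple $(a,q,q')$ is admissible, because $q,q'\in W^*(a,p,p')$. Let $\mathscr G_N$ be given by Proposition~\ref{prop:lift}. Put $n=\lfloor\kappa r^2N/200\rfloor$, and apply Proposition~\ref{prop:hua} for the values $\rho=\sqrt2\,2^lr$, $0\le l\le m$. The exceptional events have total probability at most $(m+1)4^Ne^{-n^2}$. For large $N$ this is smaller than $\bP(A_N\in\mathscr G_N)$.

We can therefore choose $A\in\mathscr G_N$ with simple spectrum, outside all these events. Let $Q,Q',\widetilde A$ be as in Proposition~\ref{prop:lift}. Let $I_0$ be the spectrum of $A$ on the range of $Q$, and put
\[
I_1=\spec\widetilde A\cap B,\qquad I_2=\spec\widetilde A\cap B'.
\]
Define $W_1,W_2,W,X$ as in Section 3.1. Then $W_1$ and $W_2$ are the spectral subspaces of $\widetilde A$ for $B$ and $B'$.

\smallskip
\textbf{Step 3. The determinant is large.}
By \eqref{eq:good}, for large $N$ and each good $\sigma$, we can choose sets $I_\sigma\subset I_1\cap D_\sigma$ and $I'_\sigma\subset I_2\cap D'_\sigma$ with $n$ elements each. Apply the chain rule \eqref{eq:chain} in both arguments. This writes $\ell(I_1,I_2\mid I_0)$ as a sum of non-negative terms. Among them, for each ordered pair of good squares, there is one term $\ell(I_\sigma,I'_{\sigma'}\mid\cdot\,)$.

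Let $\rho_{\sigma\sigma'}$ be the diameter of the smallest dyadic subsquare of $S$ containing $\sigma$ and $\sigma'$. Proposition~\ref{prop:hua} gives
\[
\ell(I_1,I_2\mid I_0)\ge\frac{n^2}{10N}\sum_{\sigma,\sigma'\ \rm good}\rho_{\sigma\sigma'}^{-2}.
\]
There are $k^24^{-l}$ dyadic subsquares of side $2^lr$. By the Cauchy--Schwarz inequality, at least $k^24^l/4$ ordered pairs of good squares lie in a common one. Since $4^{-l_0}\ge\frac34\sum_{l\ge l_0}4^{-l}$,
\[
\sum_{\sigma,\sigma'\ \rm good}\rho_{\sigma\sigma'}^{-2}\ge\frac3{8r^2}\sum_{l=0}^m4^{-l}\cdot\frac{k^24^l}4\ge\frac{mk^2}{12r^2}.
\]
Using \eqref{eq:ell} and $kr=s_0$, we conclude that for large $N$,
\begin{equation}\label{eq:low}
\tr\log(1+X^*X)\ge c_1\log k .
\end{equation}

\smallskip
\textbf{Step 4. Many angles are small.}
Let $f(w)$ be the resolvent of the restriction $\widetilde A|_W$, and let $\Pi$ be its Riesz idempotent for $B$. In the decomposition $W=W_1\oplus(W\ominus W_1)$,
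\[
\Pi=\begin{pmatrix}1&-X\\0&0\end{pmatrix}=\sum_\sigma\frac1{2\pi\qi}\oint_{\Gamma_\sigma}f(w)\,dw ,
\]
where $\Gamma_\sigma$ is the circle of radius $r/4$ concentric with $D_\sigma$. These circles are at distance at least $3r/16$ from the spectrum of $\widetilde A|_W$.

Cut each circle into $64$ equal arcs, which have length less than $r/32$. Let $w_0$ be an endpoint of one of them. The operator $f(w)$ is a restriction of $(w-\widetilde A)^{-1}$. So by Proposition~\ref{prop:lift}.$3^o$, there is $s\in[r/16,r/8]$ such that the mean of $\tr|f|^{1/4}$ on $|w-w_0|=s$ is at most $C/r^2$. Apply Lemma~\ref{lem:riesz} and sum over the $64k^2$ arcs. This gives
\begin{equation}\label{eq:up}
\tr|X|^{1/4}\le\tr|\Pi|^{1/4}\le Ck^4 .
\end{equation}

Let $\vartheta N$ be the number of singular values of $X$ exceeding $k^{c_1/4}$. For $t>k^{32}$ we have $\log(1+t^2)\le Ct^{1/8}\le Ck^{-4}t^{1/4}$. Split the singular values at $k^{c_1/4}$ and at $k^{32}$. From \eqref{eq:low} and \eqref{eq:up} we get
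\[
c_1\log k\le\log(1+k^{c_1/2})+\vartheta\log(1+k^{64})+C .
\]
Hence $\vartheta\ge c_1/200$ once $k$ is large enough. The distance from $(X\xi,\xi)\in W_2$ to $W_1$ is $\|\xi\|$. So $W_2$ has a subspace of dimension at least $c_1N/200$ in which every unit vector lies within $k^{-c_1/4}$ of $W_1$.

\smallskip
\textbf{Step 5. Passing to the limit.}
Let $P_1,P_2$ be the orthogonal projections onto $W_1,W_2$. Consider any limit in $*$-distribution of $(\widetilde A,P_1,P_2)$ as $N\to\infty$. By Proposition~\ref{prop:lift}.$2^o$ and Lemma~\ref{lem:cont}, the limits of $P_1,P_2$ are invariant for $\tilde a$ and carry the restrictions of its Brown measure to $B,B'$. By (B2) and \eqref{eq:HS}, the limit distribution is that of $(\tilde a,p_1-q,p_2-q)$.

By Step 4, $P_2(1-P_1)P_2$ has at least $c_1N/200$ eigenvalues in the closed interval $[0,k^{-c_1/2}]$ on $W_2$. Lower bounds on closed sets survive weak limits. So there is a projection $e\le p_2-q\le p'-q$ with
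\[
\varphi(e)\ge c_1/200,\qquad e(1-p)e\le e(1-p_1)e\le k^{-c_1/2}e .
\]
Consider $h=(p'-q)(1-p)(p'-q)$ in the corner $p'-q$. It does not depend on $k$. By the min--max principle, its spectral projection for $[0,k^{-c_1/2}]$ has trace at least $c_1/200$. Letting $k\to\infty$, we see that $h$ has a non-zero kernel. That kernel is $(p'-q)\wedge p$, which is zero since $q=p\wedge p'$. This contradiction completes the proof.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Projections in $\cA$ form admissible tuples with $a$. So (B1) and Theorem~\ref{thm:meet} show that $p\le p'$ is equivalent to $\nu_p\le\nu_{p'}$. In particular $p\mapsto\nu_p$ is injective. It is continuous by Lemma~\ref{lem:cont}.

We claim that if $p_n\in\Lat(a)$ and $\nu_{p_n}\to\nu$ weakly, then $(p_n)$ is Cauchy for $\|\cdot\|_2$. Otherwise there are subsequences with $\|p_{n_j}-p_{n_j'}\|_2\ge\ee>0$. We may assume that $(a,p_{n_j},p_{n_j'})$ converges in $*$-distribution to a triple $(a,p,p')$, realized in some $W^*$-probability space. This triple is admissible, and $\nu_p=\nu=\nu_{p'}$ by Lemma~\ref{lem:cont}. Theorem~\ref{thm:meet} gives $p=p'$, contradicting $\|p-p'\|_2\ge\ee$. The claim follows, and the limit of $(p_n)$ is an element of $\Lat(a)$ with measure $\nu$.

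Now let $0\le\nu\le\mu_a$. Since $\mu_a$ has no atoms, each square $\sigma$ of a grid of mesh $1/n$ contains a Borel set of $\mu_a$-measure $\nu(\sigma)$. The union $B_n$ of these sets satisfies $\mu_a|_{B_n}\to\nu$. By the claim, $P(a,B_n)$ converges to a projection $p\in\Lat(a)$ with $\nu_p=\nu$. This proves $1^o$, $2^o$ and the density in $3^o$. In the lattice of functions with values in $[0,1]$, the complemented elements are the indicator functions. This gives the rest of $3^o$.

Every $p\in\Lat(a)$ is a strong limit of hyperinvariant projections from $W^*(a)$. So it is hyperinvariant and belongs to $W^*(a)$. Conversely, a hyperinvariant projection is invariant for $a$ and commutes with every unitary in $W^*(a)'$. It therefore lies in $W^*(a)\subset\cA$. This proves $4^o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Suppose the statement fails for some $\ee$. Then there are $N_j\to\infty$ and events of probability at least $1/N_j$ on which all of the following hold:
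\begin{itemize}
\item[--] $\|A_{N_j}\|\le R$, and the $*$-distribution and eigenvalue distribution of $A_{N_j}$ are within $1/j$ of those of $a$, in fixed metrics;
\item[--] there are sets $I,I'$ with $d(\nu_I,\nu_{I'})\le1/j$ and $\|P_I-P_{I'}\|_2>\ee$.
\end{itemize}
The $*$-distributions of the triples $(A_{N_j},P_I,P_{I'})$ lie in a compact metrizable space. Suppose every point of this space had a neighborhood in which such triples occur with probability at most $e^{-\eta N_j^2}$, for some $\eta>0$ and all large $j$. A finite subcover would then contradict the lower bound $1/N_j$.

So some limit point $(a,p,p')$ of these triples is admissible. By Lemma~\ref{lem:cont}, $p$ and $p'$ are invariant and $\nu_p=\nu_{p'}$. But $\|p-p'\|_2\ge\ee$, contrary to Theorem~\ref{thm:meet}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xy}]
The conclusions depend only on the joint distribution of $x,y$. So we may write $x=x_0+s_1$ and $y=y_0+s_2$, with all four elements free, and $s_1,s_2$ centered semicircular of the same small variance. Then $c=s_1+\qi s_2$ is circular. The element $a_0=x_0+\qi y_0$ is approximated by matrices, by \cite{Vo}. Theorem~\ref{thm:main} applies, and its part $4^o$ places all the invariant projections in $W^*(x,y)$.

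For the free Poisson law we use an argument in the spirit of \cite{BV}. Its $R$-transform is $\lambda/(1-z)$. For $t\ge0$ put $K_t(z)=1/z+\lambda/(1-z)-tz$. Then
\[
\Im K_t(z)=-\psi_t(z)\Im z,\qquad\psi_t(z)=\frac1{|z|^2}-\frac\lambda{|1-z|^2}+t .
\]
For $\lambda>1$ the set $\{\psi_0>0\}$ is a bounded disc containing $0$, and its closure does not contain $1$. Take a slightly larger disc $D$ with $1\notin\overline D$. For small $t>0$ we have $\psi_t<0$ on $\partial D$.

Let $\Omega=\{z\in D:\Im z<0,\ \psi_t(z)>0\}$. On $\partial\Omega$ the function $K_t$ is real or infinite. So $K_t$ is a proper holomorphic map from $\Omega$ to the upper half-plane. Its only pole in $\overline D$ is the simple pole at $0$, so its degree is $1$. The inverse maps the upper half-plane to the lower one, is analytic at infinity, and behaves there like $1/z$. It is therefore the Cauchy transform of a compactly supported probability measure with $R$-transform $\lambda/(1-z)-tz$. The free convolution of this measure with the semicircle law of variance $t$ is the free Poisson law.
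\end{proof}

\end{document}
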